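\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Monopoles and timelike minimal submanifolds]
{Monopoles in the Yang--Mills--Higgs equations and timelike minimal submanifolds of codimension three}
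\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $SU(2)$ Yang--Mills--Higgs equations, without Higgs potential, on Minkowski space $\R^{1+N}$, $N\ge4$, as the mass $1/\e$ tends to infinity. Given a timelike minimal submanifold of codimension three with compact time slices, subject to a necessary topological condition, we construct smooth solutions that resemble a BPS monopole of width $\e$ in each of its normal spaces. The solutions exist on any compact time interval on which the submanifold is smooth and embedded. This justifies the Nambu--Goto law of motion for monopole strings and branes.
\end{abstract}
\maketitle

\section{introduction}

We show that timelike minimal submanifolds of codimension three in Minkowski space $\R^{1+N}$, $N\ge4$, arise as concentration sets for the Yang--Mills--Higgs equations
\beq
D^\alpha F_{\alpha\beta}=[\Phi,D_\beta\Phi],\qquad D^\alpha D_\alpha\Phi=0,
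\label{ymh}
\eeq
when $|\Phi|=1/\e\gg1$ at spatial infinity. Here $A$ is an $SU(2)$ connection, $D=d+[A,\cdot\,]$, $F$ is its curvature, and $\Phi$ takes values in $\g=\mathfrak{su}(2)$. We identify $\g$ with Euclidean $\R^3$, the bracket being the cross product.

On $\R^3$ the system has an explicit static solution, the BPS monopole \cite{bog,ps}:
\beq
A^0=-(1-K(r))\,\hat z\times d\hat z,\quad \Phi^0=H(r)\hat z,\qquad
K=\frac r{\sinh r},\quad H=\coth r-\frac1r,
\label{bps}
\eeq
where $r=|z|$ and $\hat z=z/r$. After rescaling it has width $\e$ and energy $4\pi/\e$. Extended trivially in $n=N-3$ further directions, it becomes a flat monopole string or brane. Formal expansions predict that a thin curved defect in a gauge theory obeys the Nambu--Goto equation, that is, sweeps out a timelike submanifold of zero mean curvature; see Gregory \cite{greg}. We prove that such motions are realized by solutions of \eqref{ymh}.

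\subsection{mathematical background}

In codimensions one and two, the hyperbolic problem has been studied by several authors. Bellettini, Novaga and Orlandi \cite{bno} obtained a conditional convergence theorem for Ginzburg--Landau wave equations. Jerrard \cite{jer} proved that suitable solutions of these equations concentrate along a given timelike minimal surface while it stays smooth. Czubak and Jerrard \cite{cj} treated the abelian Higgs model in $\R^{1+3}$, and del Pino, Jerrard and Musso \cite{djm} described scalar interfaces to arbitrary order. Slow motion of almost parallel abelian Higgs strings is studied in \cite{gee}. For \eqref{ymh} with $N=3$, where monopoles are particles, Stuart \cite{stu} justified Manton's geodesic approximation.

In codimension three the theory for curved submanifolds is recent, and it is Riemannian. Parise, Pigati and Stern \cite{pps} proved that the Yang--Mills--Higgs energy $\Gamma$-converges to the codimension three area. They asked whether solutions of large mass correspond to minimal submanifolds of codimension three \cite[Question 1.1]{pps}. In the work closest to ours, Badran \cite{bad} constructed solutions of the elliptic equations that concentrate on a nondegenerate closed minimal submanifold, provided that it is a regular level set of a map into $\R^3$.

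We know of no earlier result for curved monopole strings or branes in Lorentzian signature. Two features separate this problem from those of \cite{jer,cj,djm}. First, \eqref{ymh} is energy critical for $N=4$ and supercritical for $N\ge5$, so the existence of a smooth solution on a time interval independent of $\e$ has to be proved. Second, the monopole carries massless Coulomb fields. The linearized operator therefore has no spectral gap above its kernel, and a moving brane emits radiation that displaces it by an amount comparable to its width.

\subsection{new results}

Let $0<T_*\le\infty$, and write $x^0$ for Minkowski time. We make two assumptions.
\begin{itemize}
\item[(H1)] $\Gamma\subset(-T_*,T_*)\times\R^N$ is a smooth embedded timelike submanifold of codimension three with zero mean curvature, and $\Gamma\cap\{|x^0|\le T\}$ is compact for every $T<T_*$.
\item[(H2)] The slice $\Gamma_0=\Gamma\cap\{x^0=0\}$ is the zero set of a smooth map $\Theta:\R^N\to\R^3$ for which $0$ is a regular value.
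\end{itemize}
An orthonormal normal frame $\nu_1,\nu_2,\nu_3$ along $\Gamma$ defines coordinates $(s,y)\in\Gamma\times\R^3$ near $\Gamma$, through $(s,y)\mapsto s+y^i\nu_i(s)$. With $\mathsf m$ the Minkowski metric, the energy-momentum tensors of $(A,\Phi)$ and $\Gamma$ are
\begin{gather*}
\cT_{\alpha\beta}(A,\Phi)=F_{\alpha\gamma}\cdot F_\beta{}^\gamma+D_\alpha\Phi\cdot D_\beta\Phi
-\mathsf m_{\alpha\beta}\big(\tfrac14F_{\gamma\delta}\cdot F^{\gamma\delta}+\tfrac12D_\gamma\Phi\cdot D^\gamma\Phi\big),\\
\cT_{\alpha\beta}(\Gamma)=-\gamma_{\alpha\beta}\,\lambda_\Gamma .
\end{gather*}
Here $\gamma_{\alpha\beta}$ is the part of $\mathsf m$ tangent to $\Gamma$, and $\lambda_\Gamma$ is the Minkowski area measure.

\begin{theorem}\label{T1}
Let $N\ge4$, assume {\rm(H1)} and {\rm(H2)}, and let $0<T<T_*$. There are an orthonormal normal frame, a smooth $\R^3$-valued function $\zeta$ on $\Gamma$, and positive constants $C,\delta,\e_0$ with the following property. For $0<\e<\e_0$, the system \eqref{ymh} has a smooth solution $(A_\e,\Phi_\e)$ on $[-T,T]\times\R^N$ such that:
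\begin{itemize}
\item[(a)] Where $|y|<\delta$,
\[
\Big|A_\e-\frac1\e A^0_i\Big(\frac y\e-\zeta(s)\Big)dy^i\Big|+\Big|\Phi_\e-\frac1\e\Phi^0\Big(\frac y\e-\zeta(s)\Big)\Big|\le C .
\]
\item[(b)] With $\mathsf d=\min\{1,\operatorname{dist}(\cdot,\Gamma)\}$, the distance being Euclidean,
\[
|F_{A_\e}|+|D\Phi_\e|\le\frac C{\e^2+\mathsf d^2},\qquad \Big||\Phi_\e|-\frac1\e\Big|\le\frac C{\e+\mathsf d}.
\]
Both left-hand sides vanish outside a compact set independent of $\e$.
\item[(c)] $\Phi_\e$ vanishes transversally, and its zero set is a graph $y=\e\zeta(s)+O(\e^2)$ over $\Gamma$, with the error measured in $C^1$.
\item[(d)] For every Lipschitz tensor $\phi^{\alpha\beta}$ with compact support in $(-T,T)\times\R^N$,
\[
\Big|\Big\langle\phi,\ \frac\e{4\pi}\cT(A_\e,\Phi_\e)-\cT(\Gamma)\Big\rangle\Big|\le C\e|\ln\e|\,\|\phi\|_{W^{1,\infty}} .
\]
\end{itemize}
\end{theorem}

\begin{remark}
Neither minimality nor (H2) can be dropped. Since $\cT(A_\e,\Phi_\e)$ is divergence free, (d) forces $\cT(\Gamma)$ to be divergence free, which means that $\Gamma$ is minimal. By (c), $\Gamma_0$ is ambient isotopic to the regular zero set of $\Phi_\e(0,\cdot)$, which gives (H2). Condition (H2) is the one used in \cite{bad}. No nondegeneracy, smallness, symmetry or analyticity is required of $\Gamma$.
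\end{remark}

\begin{remark}
The theorem concerns particular solutions, whose data are prepared to high order in $\e$. We make no claim about general data, about times beyond a singularity of $\Gamma$, or about equations with a Higgs potential.
\end{remark}

\subsection{about the proofs}

We construct approximate solutions to arbitrary order and correct them by means of a linear estimate. This is also the general plan of \cite{djm} and of Hintz's work on small black holes \cite{hintz}.

\subsubsection{deforming the past}
Before time $-T$ we alter the metric so that it becomes static, and a product near $\Gamma$, while $\Gamma$ remains minimal. Deformations to a static past go back to Fulling, Narcowich and Wald \cite{fnw}. Here the deformation lets us start from a monopole at rest. The Gauss constraint then holds trivially, and no initial layer forms.

\subsubsection{matched expansions}
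Away from $\Gamma$ the field is abelian up to negligible errors, and it solves linear wave equations with multipole sources on $\Gamma$. Near $\Gamma$ we solve elliptic equations on $\R^3$. Their solvability conditions are wave equations on $\Gamma$ for the position and phase of the monopole. An abelian correction and these four modulation parameters also appear in the elliptic construction \cite{bad}. We match the two expansions to all orders, without logarithms, by working in the module generated by $1/r$ under differentiation and multiplication by polynomials.

\subsubsection{energy estimates}
The linearized equation has potentials of size $\e^{-2}$, but we need a growth rate independent of $\e$. We use the weighted energy technique of \cite{jer}: in coordinates normal to $\Gamma$, minimality makes the dangerous error terms vanish at $y=0$, so that a weighted norm of the normal derivatives controls them. The Bogomolny equation writes the normal part of the operator as $P^*P$ up to bounded terms, and this replaces the missing spectral gap. A tilt of the tangential frame removes the remaining terms of size $\e^{-1}$, which come from the electric current on the brane.

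\subsection{some examples}

Every closed one-dimensional submanifold of $\R^4$ is isotopic to a union of disjoint circles in a plane, and so satisfies (H2). The theorem therefore applies to every smooth motion of closed strings in $\R^{1+4}$, until a singularity or a contact occurs. For instance, the rotating circle
\[
(t,\sigma)\mapsto\big(t,\tfrac12e^{i(\sigma+t)},\tfrac12e^{i(\sigma-t)}\big)\in\R\times\mathbb C^2
\]
satisfies (H1) with $T_*=\infty$. In any dimension, (H2) holds if $\Gamma_0$ is isotopic to a closed hypersurface of $\R^{n+1}\subset\R^N$.

\section{notation and assumptions}

\subsection{general notation}

We add a spacelike variable $\theta$ and identify $(A,\Phi)$ with the connection $\A=A+\Phi\,d\theta$. Then \eqref{ymh} is the Yang--Mills equation $d_\A^*F_\A=0$. All fields and metrics are independent of $\theta$, and integrals never include $\theta$. We put $y^4=\theta$, so that $D_4=[\Phi,\cdot\,]$. From now on $\alpha,\beta$ run over all variables including $\theta$. The indices $a,b,c\in\{0,\dots,n\}$ refer to $\Gamma$, and $\mu,\lambda,\sigma\in\{1,\dots,4\}$ refer to the \emph{vertical} variables $(y,\theta)$. Repeated indices are summed.

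For any metric, any connection $\A$ and any $\g$-valued $1$-form $v$, we have $d_\A^*d_\A^*F_\A=0$ and $d_{\A+v}^*v=d_\A^*v$. Moreover
\begin{gather}
d_{\A+v}^*F_{\A+v}+d_{\A+v}d_\A^*v=d_\A^*F_\A+L_\A v+Q_\A(v),\label{expand}\\
(L_\A v)_\beta=-\nabla^\alpha\nabla_\alpha v_\beta+2[F^\alpha{}_\beta,v_\alpha]+\operatorname{Ric}^\alpha_\beta v_\alpha ,\label{L.def}
\end{gather}
where $Q_\A(v)$ is a sum of contractions of $v\otimes\nabla v$ and $v\otimes v\otimes v$. On functions we write $\Box_\A=d_\A^*d_\A$.

\subsection{the monopole}

The connection $\A^0=A^0+\Phi^0d\theta$ is smooth and equivariant under rotations of $\R^3$. We orient $\R^4$ so that its curvature $F^0$ is anti-self-dual; this is the Bogomolny equation. In particular $D^0_\mu F^0_{\mu\lambda}=0$. The components $F^0_{\mu\lambda}$ are even in $z$ and are $O((1+r)^{-2})$. The $1$-forms $k_\sigma=F^0_{\sigma\mu}dz^\mu$ satisfy
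\beq
k_\sigma\cdot k_\lambda=\delta_{\sigma\lambda}|D^0\Phi^0|^2,\qquad\int_{\R^3}|D^0\Phi^0|^2=4\pi .
\label{gram}
\eeq

For any connection on Euclidean $\R^4$, let $Pv=(d_\A^*v,\sqrt2\,d_\A^+v)$, where $\pm$ denote the self-dual and anti-self-dual parts. The Weitzenb\"ock formula reads
\beq
(P^*Pv)_\lambda=-D_\mu D_\mu v_\lambda+2[F^-_{\mu\lambda},v_\mu].
\label{weitz}
\eeq
For $\A^0$ we write $P_0$ and $\Delta_0=-D^0_\mu D^0_\mu$. Anti-self-duality gives $P_0k_\sigma=0$, and $P_0P_0^*=\Delta_0$ on each of the four components. We use one further fact from the literature, the nondegeneracy of the monopole:
\beq
\text{every $v\in L^2(\R^3)$ with $P_0v=0$ is a linear combination of $k_1,\dots,k_4$.}
\label{nondeg}
\eeq
See \cite{tau} and \cite[Theorem 3.1 and Corollary 3.4]{stu}; it is stated in this form, for $P_0^*P_0$, in \cite[Section 2.3]{bad}.

\subsection{change of variables}

The following proposition is proved in the Appendix.

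\begin{proposition}\label{P.geom}
There exist an interval $I=[t_0,t_1]$, a Lorentzian metric $g$ on $M=I\times\R^N$, a tubular neighborhood $\Gamma_0\times\{|y|<4\delta\}$ of $\Gamma_0$ in $\R^N$, and a smooth map $u:\R^N\setminus\Gamma_0\to S^2$, with the following properties. We write $s=(t,s')\in I\times\Gamma_0$ and $s^0=t$.
\begin{itemize}
\item[(i)] The slices $\{t=\mathrm{const}\}$ are spacelike, $\partial_t$ is timelike, and $g=\mathsf m$ for large $|x|$.
\item[(ii)] For $|y|<4\delta$ we have $u=y/|y|$ and
\[
g=h_{ab}(s,y)\,ds^ads^b+|dy+\omega\times y|^2,\qquad\nabla_y\det h\,|_{y=0}=0,
\]
where $\omega$ is an $\R^3$-valued $1$-form on $I\times\Gamma_0$ with $\omega(\partial_t)=0$.
\item[(iii)] For $t$ near $t_0$, $g=-dt^2+g_0$ with $g_0$ independent of $t$. For such $t$, also $\omega=0$ and $h$ is independent of $y$.
\item[(iv)] The Minkowski slab $[-T,T]\times\R^N$ embeds isometrically in $M$. The embedding identifies $\Gamma$ with a part of $I\times\Gamma_0$, and, for a suitable normal frame, it sends $s+y^i\nu_i(s)$ to $(s,y)$.
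\end{itemize}
\end{proposition}

We henceforth write $\Gamma$ for $I\times\Gamma_0$ and $\gamma=h(\cdot,0)$. By (i) and (ii),
\beq
h^{00}<0,\qquad (h^{ab})_{a,b\ge1}\ \text{ is positive definite}.
\label{hsign}
\eeq
In the tube we put $r=|y|$, $z=y/\e$ and $\rho=(\e^2+r^2)^{1/2}$. Points outside the tube are counted as having $r\ge4\delta$. We fix a radial cutoff $\chi(y)$ equal to $1$ for $r\le2\delta$ and to $0$ for $r\ge3\delta$. Throughout, $\e$ is small and constants are independent of $\e$.

\subsection{the background connection}

With $\nabla u=du+\chi\omega\times u$, define
\begin{align*}
B_\infty&=\chi\omega-u\times\nabla u+\beta u+(\e^{-1}-\chi/r)\,u\,d\theta,\\
B&=B_\infty+\chi K(r/\e)\,u\times\nabla u+\e^{-1}\chi\,(\coth(r/\e)-1)\,u\,d\theta .
\end{align*}
Here $\beta$ is a real $1$-form on $\R^N$ that vanishes on the tube and satisfies $d\beta=u^*\mathrm{vol}_{S^2}$ for large $|x|$. It exists because $H^2(S^{N-1};\R)=0$. The connection $B$ is smooth, and $B-B_\infty$ decays exponentially in $r/\e$.

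The section $u$ is parallel for $B_\infty$. Hence $F_{B_\infty}=\cF u$ for a real $2$-form $\cF$, which is independent of $\e$ and vanishes for large $|x|$. Write $\nabla y=dy+\omega\times y$ and $\nabla y^4=d\theta$, and let $\Omega$ be the curvature of $\omega$. For $r<2\delta$,
\begin{gather}
\cF=\frac{\Omega\cdot y}r-\frac{y\cdot(\nabla y\times\nabla y)}{2r^3}-d\Big(\frac1r\Big)\wedge d\theta,\label{cF}\\
F_B=\frac1{2\e^2}F^0_{\mu\lambda}(z)\,\nabla y^\mu\wedge\nabla y^\lambda+\Omega-(1-K(|z|))\big(\Omega-(\Omega\cdot u)u\big).\label{FB}
\end{gather}

We modulate the monopole by changing the metric and keeping $B$ fixed. Given a smooth map $\xi=(\xi',\xi^4):\Gamma\to\R^3\times\R$, let
\[
\Xi(s,y,\theta)=(s,\,y+\e\chi\xi',\,\theta+\e\chi\xi^4),\qquad g_\xi=\Xi^*(g+d\theta^2),
\]
with $\Xi$ the identity outside the tube. This diffeomorphism commutes with translations in $\theta$. Thus it carries $\theta$-independent Yang--Mills connections for $g_\xi$ to those for $g+d\theta^2$. Put $\eta=\nabla\xi=(d\xi'+\omega\times\xi',d\xi^4)$. For $r<2\delta$,
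\beq
\begin{gathered}
g_\xi=h_{ab}\,ds^ads^b+\sum_\mu(\nabla y^\mu+\e\eta^\mu)^2,\qquad g_\xi^{-1}=h^{ab}e_a\otimes e_b+\partial_\mu\otimes\partial_\mu,\\
e_a=\bar e_a-\e\eta_a^\mu\partial_\mu,\qquad\bar e_a=\partial_a-(\omega_a\times y)\cdot\partial_y ,
\end{gathered}
\label{gxi}
\eeq
where $h$ is now evaluated at $(s,y+\e\xi')$. With $|h|=|\det h|$, minimality gives
\beq
\partial_\mu\ln|h|=O(\rho).
\label{min}
\eeq

Finally we introduce the gauge-fixed operator
\[
E(\xi,w)=d_\A^*F_\A+d_\A d_\A^*w,\qquad\A=B+w,
\]
computed in the metric $g_\xi$. If $B$ is replaced by $B_\infty$, and $w=\alpha u$ for a real $1$-form $\alpha$, then $E$ becomes
\beq
(d_\xi^*\cF+\Box_\xi\alpha)\,u,\qquad\Box_\xi=d_\xi^*d+d\,d_\xi^* ,
\label{abelian}
\eeq
where $d^*_\xi$ is the codifferential of $g_\xi$. We write $\Box$ for $\Box_\xi$ with $\xi=0$.

\section{the inner and outer problems}

\subsection{homogeneous terms}

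Let $Y_\ell$ stand for any homogeneous harmonic polynomial of degree $\ell$ on $\R^3$. Set
\[
\cS=\operatorname{span}\{r^pY_\ell:\ p\text{ odd},\ p\ge-2\ell-1\},\qquad\cH=\cS\oplus\{\text{polynomials}\}.
\]
Polynomials are spanned by the $r^pY_\ell$ with $p\ge0$ even. For $\varphi\in\cH$, let $\Pi^+\varphi$ be the sum of its terms with $p=0$. Let $\Pi^-\varphi$ be the sum of its terms with $p=-2\ell-1$, which we call \emph{multipoles}.

\begin{lemma}\label{L.H}
The space $\cS$ is closed under differentiation and under multiplication by polynomials. For $\varphi\in\cH$, the three quantities $\Delta\varphi\in\cH$, $\Pi^+\varphi$ and $\Pi^-\varphi$ can be prescribed arbitrarily, and they determine $\varphi$. If $\Delta\varphi\in\cS$ and $\Pi^+\varphi=0$, then $\varphi\in\cS$.
\end{lemma}

\begin{proof}
We have $z^iY_\ell=Y_{\ell+1}+r^2\partial_iY_\ell/(2\ell+1)$ for some $Y_{\ell+1}$, and hence
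\[
\partial_i(r^pY_\ell)=p\,r^{p-2}Y_{\ell+1}+\frac{p+2\ell+1}{2\ell+1}\,r^p\,\partial_iY_\ell .
\]
The last term could leave $\cS$ only if $p=-2\ell-1$, and then its coefficient vanishes. This proves the first claim. The others follow from $\Delta(r^pY_\ell)=p(p+2\ell+1)r^{p-2}Y_\ell$.
\end{proof}

\subsection{the inner problem}

We call a function \emph{rapid} if it and all its derivatives decay faster than every power of $r$. Let $\cW$ be the space of smooth maps $v:\R^3\to\g$ such that
\begin{itemize}
\item the maps $Rv(R^{-1}\cdot)$, $R\in SO(3)$, span a finite-dimensional space, in which case we say that $v$ has \emph{finite type};
\item for $r\ge1$, $v-\varphi\hat z$ is rapid for some $\varphi\in\cH$, which we denote by $\tail v$.
\end{itemize}
Since $D^0_\mu\hat z$ is rapid, the operators $D^0_\mu$ preserve $\cW$. They act on tails as $\partial_1,\partial_2,\partial_3$ and $0$. Let $\vartheta$ be a radial cutoff that vanishes near $0$ and equals $1$ for $r\ge1$.

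\begin{lemma}\label{L.scalar}
Given $f\in\cW$ and a harmonic polynomial $q$, there is a unique $v\in\cW$ with $\Delta_0v=f$ and $\Pi^+\tail v=q$.
\end{lemma}

\begin{proof}
After subtracting $\vartheta\varphi\hat z$, where $-\Delta\varphi=\tail f$ and $\Pi^+\varphi=q$, we may assume that $f$ is rapid and $q=0$. The Kato and Sobolev inequalities give $\|v\|_{L^6}\le C\|D^0v\|_{L^2}$ for test functions. So the Lax--Milgram lemma provides a unique solution in the completion for the norm $\|D^0v\|_{L^2}$. By uniqueness it has finite type. The coefficients of $\Delta_0$ are bounded together with their derivatives, so $v$ and its derivatives tend to zero at infinity.

Write $v=\varphi\hat z+v'$ with $v'\perp\hat z$. Up to rapid coefficients, $\Delta_0$ preserves this splitting, and on $v'$ it contains the mass term $H^2\to1$. Thus, for large $r$, $\Delta\varphi$ is rapid, and by Kato's inequality $(-\Delta+\frac12)|v'|\le C_mr^{-m}$ for every $m$. Comparison with multiples of $r^{-m}$, followed by interpolation, shows that $v'$ is rapid. The function $\varphi$ contains finitely many spherical harmonics and tends to zero. Solving the radial equations, we see that it is a finite sum of multipoles plus a rapid function. Hence $v\in\cW$.

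If $f=0$ and $q=0$, the tail of any solution is a sum of multipoles. Then $|v|^2$ is subharmonic and tends to zero, so $v=0$.
\end{proof}

We write $\Delta_0^{-1}f$ for the solution with $q=0$. For $f\in\cW^4$, the integral $\int_{r<R}f\cdot k_\sigma$ is a finite combination of powers of $R$ and $\ln R$, plus $o(1)$, as $R\to\infty$. Let $c_\sigma(f)$ be its constant term, and $c=(c_1,\dots,c_4)$.

\begin{lemma}\label{L.vector}
There is a linear map $\Lambda$ with the following property. Let $f\in\cW^4$, and let $q$ be a quadruple of harmonic polynomials, with part of degree one $q_1$. If $c(f)=\Lambda q_1$, then there is $v\in\cW^4$ with $P_0^*P_0v=f$ and $\Pi^+\tail v=q$.
\end{lemma}

\begin{proof}
{\bf Step 1.} For any $v\in\cW^4$, \eqref{weitz} and Green's formula give
\[
\int_{r<R}P_0^*P_0v\cdot k_\sigma=\int_{r=R}\big(v\cdot D^0_rk_\sigma-D^0_rv\cdot k_\sigma\big).
\]
The components of $\tail k_\sigma$ have the form $r^{-3}Y_1$. So only the terms of $\tail v$ with homogeneity $1$ and $\ell=1$ contribute to the constant term. These terms have $p=0$, and they form the part of degree one of $\Pi^+\tail v$. Thus $c(P_0^*P_0v)$ is a linear function of that part, which defines $\Lambda$. Subtracting $\vartheta\varphi\hat z$ as in Lemma \ref{L.scalar}, we may assume that $q=0$ and that $f$ is rapid and orthogonal to every $k_\sigma$.

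{\bf Step 2.} Let $\psi=\Delta_0^{-1}P_0f$. Its tail consists of multipoles, so $\psi=O(r^{-1})$ and $P_0^*\psi=O(r^{-2})$. Then $f-P_0^*\psi$ is an $L^2$ element of the kernel of $P_0$. An integration by parts shows that it is orthogonal to every $k_\sigma$, so it vanishes by \eqref{nondeg}. Now $v=P_0^*\Delta_0^{-1}\psi$ satisfies $P_0v=\psi$ and $P_0^*P_0v=f$. By Lemma \ref{L.H} its tail lies in $\cS^4$, so $\Pi^+\tail v=0$.
\end{proof}

We will apply these lemmas to finite sums of elements of $\cW$ with coefficients that are smooth in $s$. Choosing the solutions linearly in the data, we obtain solutions of the same form, which vanish for those $s$ at which the data vanish.

\subsection{the outer problem}

A smooth real $1$-form $\alpha$ on $(M\setminus\Gamma)\times\R_\theta$ is \emph{admissible} if it vanishes for large $|x|$ and near $\Gamma\cap\{t=t_0\}$, and if it has an asymptotic expansion $\alpha\sim\sum_{d\ge d_0}\alpha_d$ as $y\to0$ that may be differentiated term by term. Here the components of $\alpha_d$ with respect to $ds^a,dy^\mu$ are finite sums of smooth functions of $s$ times elements of $\cH$, homogeneous of degree $d$ in $y$.

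\begin{lemma}\label{L.outer}
Let $S$ be admissible. Let $q=\sum_dq_d$ be a $1$-form whose components are finite sums of multipoles, with smooth coefficients vanishing for $t$ near $t_0$. Then there is an admissible $\alpha$, with zero Cauchy data at $t_0$, such that $\Box\alpha=S$ off $\Gamma$ and $\Pi^-\alpha_d=q_d$ for all $d$. If $m\ge0$ and $S_{d-2}=q_d=0$ for $d<-m$, then $\alpha_d=0$ for $d<-m$.
\end{lemma}

\begin{proof}
By Proposition \ref{P.geom}(ii), $\Box+\Delta_y$ lowers the degree of homogeneity by at most one. So Lemma \ref{L.H} lets us solve $\Box\sum\alpha'_d=\sum S_d$ recursively in $d$, with $\Pi^-\alpha'_d=q_d$ and $\Pi^+\alpha'_d=0$. All the $\alpha'_d$ vanish on a common interval of times near $t_0$. Borel summation gives an admissible $\alpha'$ with this expansion, vanishing for $t$ near $t_0$. The form $S-\Box\alpha'$ vanishes to infinite order at $\Gamma$, and so is smooth on $M$.

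Let $\alpha''$ be the smooth solution of $\Box\alpha''=S-\Box\alpha'$ with zero Cauchy data. By finite speed of propagation it is admissible, and its expansion consists of polynomials. Take $\alpha=\alpha'+\alpha''$.
\end{proof}

\section{approximate solutions}

The goal of this section is the following proposition.

\begin{proposition}\label{P.approx}
There is a constant $C_0$ such that, for every integer $J\ge1$, one can find $\xi=\sum_{j\le J}\e^j\xi_j$ and a smooth $1$-form $w$, depending on $\e$, with
\beq
|\partial^lE(\xi,w)|\le C_{l,J}\,\e^{J/2-C_0-l},\qquad|\partial^lw|\le C_{l,J}\,\e^{-l}\qquad(l\ge0).
\label{resid}
\eeq
The $\xi_j$ are smooth, are independent of $\e$ and $J$, and vanish for $t$ near $t_0$. The form $w$ is supported in a fixed compact set and has zero Cauchy data at $t_0$.

The curvature $F$ of $\A=B+w$ is bounded for $r\ge\delta$. Moreover, there is a smooth $1$-form $\kappa$ on $\Gamma$ such that, with $\tilde e_a=\bar e_a-\e\kappa_a\partial_4$, we have for $r<2\delta$
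\beq
|F(\tilde e_a,\cdot)|\le C,\qquad|F^+_{\mu\lambda}|\le C,\qquad|F_{\mu\lambda}-\e^{-2}F^0_{\mu\lambda}(z)|\le C(1+\e\rho^{-2}).
\label{curv}
\eeq
Here $F^+$ is the self-dual part of the vertical block $(F_{\mu\lambda})$.
\end{proposition}

Let $\cC$ be the space of forms $w=w_a\,ds^a+w_\mu\,dy^\mu$ whose components are finite sums of smooth functions of $s$ times elements of $\cW$, evaluated at $z=y/\e$. We write $w_\perp=(w_\mu)$. Let $L_0$ act as $\Delta_0$ on each $w_a$ and as $P_0^*P_0$ on $w_\perp$.

\begin{lemma}\label{L.exp}
For smooth $\xi$ and $w\in\cC$, Taylor expansion in $\e$ at fixed $(s,z)$ gives
\beq
\e^2E(\xi,w)\sim L_0w+\sum_{j\ge1}\e^j\cN_j(\xi,w),
\label{inner}
\eeq
where $\cN_j(\xi,w)\in\cC$ is polynomial in $\xi$, $w$ and their derivatives. The tail of this series is the corresponding expansion of $\e^2(d^*_\xi\cF+\Box_\xi\tail w)$. Furthermore
\beq
c\big(\cN_1(\xi,w)_\perp\big)=4\pi\,\nabla^a\nabla_a\xi+\mathcal A_w(\xi,d\xi),
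\label{jacobi}
\eeq
where $\mathcal A_w$ is affine in $(\xi,d\xi)$, with coefficients smooth in $s$ and determined by $w$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Every coefficient in the expansion is built from $\A^0$, $w$ and polynomials in $z$ by differentiations and products. It is therefore smooth and of finite type. Modulo rapid functions we may replace $B$ by $B_\infty$ and $w$ by $(\tail w)u$. By \eqref{abelian}, \eqref{cF} and Lemma \ref{L.H}, the coefficients belong to $\cC$ and have the stated tails.

{\bf Step 2.} We compute $d_B^*F_B$ in the frame $e_a,\partial_\mu$ of \eqref{gxi}. The bracket $[e_a,e_b]=-W^\mu_{ab}\partial_\mu$ is $O(\rho)$, and $[e_a,\partial_\mu]$ is the rotation of $\partial_\mu$ by $\omega_a$. Let $\nabla_a$ denote $D_a=D_{e_a}$, with $\omega$ also acting on vertical indices. Integration by parts gives, for any $2$-form $F$,
\begin{align*}
(d^*F)_\mu&=-|h|^{-1/2}\big[D_\lambda(|h|^{1/2}F_{\lambda\mu})+\nabla_a(|h|^{1/2}h^{ab}F_{b\mu})\big]+\tfrac12W^\mu_{ab}F^{ab},\\
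(d^*F)^a&=-|h|^{-1/2}\big[D_\lambda(|h|^{1/2}h^{ab}F_{\lambda b})+D_c(|h|^{1/2}F^{ca})\big].
\end{align*}
By \eqref{FB}, the components of $F_B$ at fixed $z$ are
\[
F_{\lambda\mu}=\e^{-2}F^0_{\lambda\mu},\qquad F_{a\mu}=-\e^{-1}\eta_a^\sigma F^0_{\sigma\mu},\qquad F_{ab}=O(1).
\]
By equivariance $F^0_{\sigma\mu}$ is parallel along $\bar e_a$, so $\nabla_aF^0_{\sigma\mu}=-\eta_a^\lambda D^0_\lambda F^0_{\sigma\mu}$. Proposition \ref{P.geom}(ii) gives $\partial_\sigma\ln|h|^{1/2}=\e V^\sigma+O(\e^2)$, with $V$ linear in $z+\xi'$. Using $D^0_\lambda F^0_{\lambda\mu}=0$, we find that $(d_B^*F_B)^a=O(\e^{-1})$ and
\beq
\e^2(d_B^*F_B)_\perp=\e\big[(\nabla^a\nabla_a\xi-V)^\sigma k_\sigma-\gamma^{ab}\eta_a^\lambda\eta_b^\sigma D^0_\lambda k_\sigma\big]+O(\e^2).
\label{dFB}
\eeq
In particular, $\e^2d_B^*F_B$ has no terms of order $\e^j$ with $j\le0$.

{\bf Step 3.} By \eqref{expand}, the rest of $\e^2E$ is $\e^2L_Bw+\e^2Q_B(w)$. Its term of order $\e^0$ is $L_0w$, by \eqref{L.def} and \eqref{weitz}. Its term of order $\e$ is affine in $(\xi,d\xi)$. Indeed, the coefficients of $g_\xi$ are smooth functions of $(s,\e z,\e\xi,\e\,d\xi)$, and each derivative falling on them is accompanied by a further factor $\e$.

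Finally, $k_\sigma$ is even and $D^0_\lambda k_\sigma$ is odd. So $c$ annihilates the term of \eqref{dFB} that is quadratic in $\eta$, and \eqref{jacobi} follows from \eqref{gram}.
\end{proof}

\begin{lemma}\label{L.formal}
There are smooth $\xi_j$ and $w_j\in\cC$, vanishing for $t$ near $t_0$, and admissible $\alpha_m\sim\sum_{d\ge-m}\alpha_{m,d}$ with zero Cauchy data at $t_0$, for $j,m\ge0$, with the following properties. For $\xi=\sum\e^j\xi_j$, we have as formal power series
\beq
\e^2E\Big(\xi,\sum\e^jw_j\Big)=0\ \text{ at fixed }(s,z),\qquad d_\xi^*\cF+\Box_\xi\sum\e^m\alpha_m=0\ \text{ off }\Gamma .
\label{formal}
\eeq
The two series match, in the sense that
\beq
\tail w_j=\sum_{m\ge0}\alpha_{m,j-m}(s,z).
\label{match}
\eeq
\end{lemma}

\begin{proof}
{\bf Step 1.} Expand $d^*_\xi\cF=\sum\e^mS_m$ and $\Box_\xi=\Box+\sum_{l\ge1}\e^l\Box_l$. Here $S_m$ and $\Box_m$ depend only on $\xi_0,\dots,\xi_{m-1}$. The forms $S_m$ are admissible by \eqref{cF} and Proposition \ref{P.geom}(iii). By Lemma \ref{L.exp}, the coefficient of $\e^j$ in the first equation of \eqref{formal} is $L_0w_j+R_j$. Here $R_0=0$, and $R_j$ depends only on the $\xi_i,w_i$ with $i<j$. With the convention that $w_j=0$ for $j<0$, we will solve
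\begin{align}
\Box\alpha_m&=-S_m-\sum_{l=1}^m\Box_l\alpha_{m-l},&\Pi^-\alpha_{m,d}&=\Pi^-(\tail w_{m+d})_d\quad(d<0),\tag{$O_m$}\\
L_0w_j&=-R_j,&\Pi^+\tail w_j&=\sum_{m=0}^j\Pi^+\alpha_{m,j-m}.\tag{$I_j$}
\end{align}

{\bf Step 2.} Lemma \ref{L.outer} gives $\alpha_0$. The polynomial prescribed in $(I_0)$ is constant, so Lemmas \ref{L.scalar} and \ref{L.vector} give $w_0$.

Now let $j\ge1$, and suppose that $\alpha_i,w_i$ are known for $i<j$ and $\xi_i$ for $i<j-1$. By Lemma \ref{L.vector}, $(I_j)$ will be solvable provided that
\beq
c(R_{j,\perp})+\Lambda\,\Pi^+(\alpha_{j-1,1})_\perp=0 .
\label{solv}
\eeq
This condition does not involve $\alpha_j$. The unknown $\xi_{j-1}$ enters $R_j$ only through $\cN_1$: we have $R_1=\cN_1(\xi_0,w_0)$, and for $j\ge2$ the form $R_j$ equals $\partial_\xi\cN_1(\xi_0,w_0)\xi_{j-1}$ plus known terms. By \eqref{jacobi}, in both cases \eqref{solv} is a \emph{linear} system of wave equations on $(\Gamma,\gamma)$ for $\xi_{j-1}$. Its source vanishes for $t$ near $t_0$, since $d_B^*F_B=0$ there when $\xi=0$ and $r<2\delta$. We solve it on all of $\Gamma$ with zero Cauchy data.

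Next we solve $(O_j)$, whose data are now known, and then $(I_j)$. This completes the induction and gives \eqref{formal}.

By Step 2 of the proof of Lemma \ref{L.exp}, $S_m$ contains only degrees $d\ge-m-1$. Each $\Box_l$ lowers degrees by at most two, and the multipoles prescribed in $(O_m)$ have degree at least $-m$. By induction and the last assertion of Lemma \ref{L.outer}, $\alpha_{m,d}=0$ for $d<-m$.

{\bf Step 3.} We prove \eqref{match} by induction on $j$. Take tails in the first equation of \eqref{formal}. In the second, expand at $\Gamma$, substitute $y=\e z$ and multiply by $\e^2$. By Lemma \ref{L.exp}, both procedures give the same recursion: the Laplacian of the $j$-th term is a fixed expression in the earlier terms. Hence, in each degree, the two sides of \eqref{match} have the same Laplacian. They have the same images under $\Pi^\pm$ by $(O_m)$ and $(I_j)$. By Lemma \ref{L.H} they are equal.
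\end{proof}

\begin{proof}[Proof of Proposition \ref{P.approx}]
{\bf Step 1.} Let $\xi=\sum_{j\le J}\e^j\xi_j$ and
\begin{gather*}
w^{\rm in}=\sum_{j\le J}\e^jw_j(s,y/\e),\qquad w^{\rm out}=u\sum_{m\le J}\e^m\alpha_m,\\
w=\chi(y/\sqrt\e)\,w^{\rm in}+\big(1-\chi(y/\sqrt\e)\big)\,w^{\rm out}.
\end{gather*}
By \eqref{match}, $\tail w_j$ has degree at most $j$, so $\e^jw_j=O(\rho^j)$. Also $\e^m\alpha_m=O((\e/r)^m)$. In all estimates of this step, each derivative costs at most a factor $\e^{-1}$. This gives the bound for $w$ in \eqref{resid}. The assertions about the support and the Cauchy data are clear.

For $r\le3\delta\sqrt\e$, expand the coefficients of $g_\xi$ in $(y,\e)$ to a sufficiently high finite order. The terms of $\e^2E(\xi,w^{\rm in})$ of order at most $J$ cancel by \eqref{formal}. The others are $O(\e^{-C}\rho^{J+1})$, with an exponent $C$ independent of $J$.

For $r\ge2\delta\sqrt\e$, the difference $B-B_\infty$ is smaller than every power of $\e$. So \eqref{abelian} and \eqref{formal} give $E(\xi,w^{\rm out})=O(\e^{(J+1)/2}r^{-3})$.

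Where both conditions hold, \eqref{match} shows that $w^{\rm in}-w^{\rm out}$ is a sum of three kinds of terms: rapid functions of $z$; finitely many terms $\e^m\alpha_{m,j-m}u$ with $j\le J<m$; and remainders of size $\e^mr^{J-m+1}$ with $m\le J$. Each is $O(\e^{J/2})$. This proves \eqref{resid}.

{\bf Step 2.} We identify $w_0$. Since $L_0w_0=0$, its tail is the sum of multipoles and of a term independent of $z$. In particular $\alpha_{0,0}$ is independent of $y$; let $\kappa_a(s)$ be its $ds^a$ component. As $\Delta_0\Phi^0=0$ and $\tail\Phi^0=1-1/r$, Lemma \ref{L.scalar} gives
\beq
w_{0,a}=\kappa_a\Phi^0 .
\label{w0a}
\eeq
The tail of $P_0w_{0,\perp}$ consists of multipoles, and $\Delta_0P_0w_{0,\perp}=P_0P_0^*P_0w_{0,\perp}=0$. By the same lemma,
\beq
P_0w_{0,\perp}=0 .
\label{w0perp}
\eeq

{\bf Step 3.} For $r\ge2\delta\sqrt\e$ we have $d\alpha_0=O(1)$, because $\alpha_{0,0}$ is independent of $y$. For $m\ge1$ we have $\e^md\alpha_m=O(\e^mr^{-m-1})=O(1)$. On the overlap, the terms in $w^{\rm in}-w^{\rm out}$ listed in Step 1 are $O(\sqrt\e)$, and their first derivatives are bounded. They are parallel to $u$ up to rapid terms. So $F=F_B+O(1)$ in this region. Since $\e\rho^{-2}=O(1)$ there, \eqref{FB} gives \eqref{curv}, as well as the bound for $r\ge\delta$.

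For $r\le2\delta\sqrt\e$ and $j\ge1$, we have $\e^{j-1}D^0_\mu w_j=O(\rho^{j-1})$. Hence $F=F_B+d_Bw_0+O(1)$. The vertical block of $d_Bw_0$ is $\e^{-1}(D^0_\mu w_{0,\lambda}-D^0_\lambda w_{0,\mu})$. It is $O(\e\rho^{-2})$, and it is anti-self-dual by \eqref{w0perp}. This gives the last two estimates of \eqref{curv}. By \eqref{FB} and \eqref{w0a}, $F(\bar e_a,\bar e_b)=O(1)$ and
\[
F(\bar e_a,\partial_\mu)=-\e^{-1}\kappa_aD^0_\mu\Phi^0+O(1)=\e\kappa_aF(\partial_4,\partial_\mu)+O(1).
\]
The first estimate of \eqref{curv} follows.
\end{proof}

\section{energy estimates}

In this section $\A$ and $g_\xi$ are those of Proposition \ref{P.approx}, and all fields are supported in a fixed compact subset of $M$. We write $\|\cdot\|$ for the $L^2$ norm on a slice $\{t=\mathrm{const}\}$. The norm $\|\cdot\|_k$ is the sum of these norms over all space-time derivatives of order at most $k$.

\begin{proposition}\label{P.energy}
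For every smooth $\g$-valued $1$-form $v$ and every $t\in I$,
\[
\|v(t)\|\le C\Big(\|v(t_0)\|+\|Dv(t_0)\|+\int_{t_0}^t\|L_\A v\|\,dt'\Big).
\]
The same estimate holds for $\g$-valued functions, with $\Box_\A$ in place of $L_\A$.
\end{proposition}

We will also use the standard energy estimate, obtained with the multiplier $D_t\psi$. It states that a $\g$-valued function $\psi$ has an energy $\cE'(\psi)$, comparable to $\|D\psi\|^2+\|\psi\|^2$, that satisfies
\beq
\frac d{dt}\cE'\le C\cE'+C(\cE')^{1/2}\big(\|\Box_\A\psi\|+\||F|\psi\|\big).
\label{std}
\eeq
Here $D\psi$ includes $D_4\psi$.

\begin{proof}[Proof of Proposition \ref{P.energy}]
In Steps 1--3 we assume that $v$ is supported in $\{r<2\delta\}$.

{\bf Step 1.} We first rewrite the equation. Fix finitely many vector fields $Z^a(s)\partial_a$ that span every tangent space of $\Gamma$. Let $U_\tau$ be the list of the functions $v(Z^a\tilde e_a)$, let $U_\perp=(v_\mu)$, and let $U=(U_\tau,U_\perp)$. Then $|U|$ is comparable to $|v|$. Write $D_\tau=(D_a)$, where $D_a=D_{e_a}$, and $D_\perp=(D_\mu)$. Extend $P$ by setting
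\[
PU=(D_\perp U_\tau,\ PU_\perp),
\]
where on $U_\perp$ the operator $P$ is formed from the restriction of $\A$ to $\{s=\mathrm{const}\}$. We claim that
\beq
-|\gamma|^{-1/2}D_a\big(|\gamma|^{1/2}h^{ab}D_bU\big)+P^*PU=\mathcal R,
\label{Ueq}
\eeq
where
\beq
|\mathcal R|\le C\big(|L_\A v|+|D_\tau U|+|PU|+\rho|D_\perp U|+\rho^{-1}|U_\tau|+|U|\big).
\label{Rbd}
\eeq

The fields $e_a,\partial_\mu$ preserve the coordinate volume. So by \eqref{gxi} and \eqref{min}, $\Box_\A U$ equals the first term of \eqref{Ueq} minus $D_\mu D_\mu U$, up to an error $O(|D_\tau U|+\rho|D_\perp U|)$. For a vector field $Z$ with bounded derivatives, \eqref{L.def} gives
\[
\Box_\A(v(Z))=(L_\A v)(Z)-2[F^\alpha{}_\beta Z^\beta,v_\alpha]-2(\nabla_\alpha v)(\nabla^\alpha Z)+O(|v|).
\]
In the term containing $\nabla Z$, the directions $e_a$ contribute $O(|D_\tau U|+|U|)$. For the vertical directions, note that the flow of $e_a$ acts on the vertical fibres by Euclidean isometries. Hence $\nabla_{\partial_\mu}\partial_\lambda=0$, and $\nabla_{\partial_\mu}e_a$ is a bounded combination of the $e_b$. Recall also that $e_a-\tilde e_a$ is $\e$ times a vertical field whose coefficients depend only on $s$.

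If $Z=Z^a\tilde e_a$, the vertical directions therefore contribute $O(|D_\perp U_\tau|+\e|D_\perp U|+|U|)$. The curvature term is $O(|U|)$ by \eqref{curv}.

If $Z=\partial_\lambda$, the vertical directions contribute nothing. The curvature term is $-2$ times
\[
[F_{\mu\lambda},v_\mu]+h^{ab}[F(e_a,\partial_\lambda),v(e_b)].
\]
By \eqref{weitz} and the bound on $F^+$, the first part combines with $-D_\mu D_\mu$ to give $P^*P$, up to $O(|U|)$. The second part is at most
\[
C(1+\e\rho^{-2})(|U_\tau|+\e|U|)\le C(\rho^{-1}|U_\tau|+|U|).
\]
This proves the claim.

{\bf Step 2.} Next we show that
\beq
\|\rho D_\perp U\|+\|\rho^{-1}U_\tau\|\le C(\|PU\|+\|U\|),\qquad\e\|D_\perp U\|\le C(\e\|PU\|+\|U\|).
\label{weighted}
\eeq
The bound for $\rho^{-1}U_\tau$ follows from Kato's inequality and Hardy's inequality in $\R^3$. For the others it suffices to consider $U_\perp$. Multiply \eqref{weitz} by $\rho^2U_\perp$ and integrate. Since $|\nabla\rho|\le1$ and $\rho^2|F_{\mu\lambda}|\le C$, we get
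\[
\|\rho D_\perp U_\perp\|^2\le C\big(\|\rho PU\|^2+\|U\|^2+\|\rho D_\perp U_\perp\|\,\|U\|\big).
\]
This gives the first inequality. Multiplying instead by $\e^2U_\perp$ gives the second.

Let $\cQ=\|D_\tau U\|^2+\|PU\|^2+\|U\|^2$. We conclude that $\|\mathcal R\|\le C(\|L_\A v\|+\cQ^{1/2})$.

{\bf Step 3.} We use the multiplier $D_YU$, where $Y=\tilde e_0=\partial_t-\e\kappa_0\partial_4$; recall that $\omega_0=0$. We have $[Y,\partial_\mu]=0$, and $[Y,e_a]$ is vertical of size $O(\rho)$. As $F(Y,\cdot)$ is bounded,
\[
|[D_Y,P]U|\le C|U|,\qquad|[D_Y,D_a]U|\le C(\rho|D_\perp U|+|U|).
\]
Also $D_YU=D_0U+O(\e|D_\perp U|)$. By \eqref{weighted}, these three quantities have norm at most $C\cQ^{1/2}$.

Multiply \eqref{Ueq} by $D_YU$ and integrate over a slice, with respect to $|\gamma|^{1/2}ds'\,dy$. Integrating by parts and using the commutator bounds, we obtain
\[
\frac d{dt}\int\mathsf e\le C\cQ+C\cQ^{1/2}\|L_\A v\|,
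\]
where
\begin{align*}
\mathsf e&=-h^{0b}D_bU\cdot D_YU+\tfrac12h^{ab}D_aU\cdot D_bU+\tfrac12|PU|^2\\
&=-\tfrac12h^{00}|D_0U|^2+\tfrac12\sum_{a,b\ge1}h^{ab}D_aU\cdot D_bU+\tfrac12|PU|^2+O(\e|D_\tau U||D_\perp U|).
\end{align*}
By \eqref{hsign} and the second inequality of \eqref{weighted}, the quantity $\cE(v)=\int(\mathsf e+C_1|U|^2)$ is comparable to $\cQ$, if $C_1$ is a large constant and $\e$ is small. Since $\partial_t|U|^2=2U\cdot D_YU$, we arrive at
\beq
\frac d{dt}\cE\le C\cE+C\cE^{1/2}\|L_\A v\|.
\label{Ein}
\eeq

{\bf Step 4.} For general $v$, write $v=v_1+v_2$ with $v_1=\chi(2y)v$. We apply \eqref{Ein} to $v_1$. We apply \eqref{std} to the components of $v_2$, which are supported in $\{r\ge\delta\}$, where $F$ is bounded. The commutator of $L_\A$ with the cutoff is supported in $\{\delta\le r\le\frac32\delta\}$ and is $O(|Dv|+|v|)$. By \eqref{weighted}, its norm is at most $C(\cE(v_1)+\cE'(v_2))^{1/2}$. Gr\"onwall's inequality for $\cE(v_1)+\cE'(v_2)$ completes the proof for $1$-forms.

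A function $\psi$ satisfies \eqref{Ueq} and \eqref{Rbd} with $U=U_\tau=\psi$ and with $\Box_\A\psi$ in place of $L_\A v$. So the same proof applies.
\end{proof}

For higher derivatives we can afford to lose powers of $\e$.

\begin{proposition}\label{P.higher}
For every $k\ge0$ there is an exponent $m_k$, independent of $J$, such that
\[
\sup_{[t_0,t]}\|v\|_{k+1}\le C\e^{-m_k}\Big(\|v(t_0)\|_{k+1}+\sup_{[t_0,t]}\|L_\A v\|_k\Big).
\]
\end{proposition}

\begin{proof}
We treat the components $v_\beta$ in the coordinates $(t,x,\theta)$ as functions. Let $D^l$ denote any product of $l$ covariant derivatives in coordinate directions. The derivatives of $g_\xi$ are bounded, and $|\partial^l\A|\le C\e^{-1-l}$ on our compact set. Commuting derivatives in \eqref{L.def}, we find
\[
|\Box_\A D^lv_\beta|\le|D^lL_\A v|+C|D^{l+1}v|+C\e^{-l-2}\sum_{i\le l}|D^iv| .
\]
The highest derivatives on the right have bounded coefficients, because the commutator of two covariant derivatives has order zero. By \eqref{std} and Gr\"onwall's inequality, $\|D^{l+1}v\|$ is therefore controlled by the data, by $\|D^lL_\A v\|$, and by $\e^{-l-2}$ times norms of lower order. We use induction on $l$, starting from Proposition \ref{P.energy}. Passing between covariant and ordinary derivatives costs a fixed power of $\e$.
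\end{proof}

\section{Proof of Theorem \ref{T1}}

Fix $k=N+3$. Let $\A=B+w$ be given by Proposition \ref{P.approx}, with $J$ to be chosen below. We begin with an observation about the Gauss constraint. Near $t_0$ the metric is $-dt^2+g_0+d\theta^2$, and $B$ is static with $B(\partial_t)=0$. Therefore
\beq
(d_{\A'}^*F_{\A'})(\partial_t)=0\ \text{ at }t=t_0,\quad\text{if $\A'-B$ has zero Cauchy data}.
\label{gauss}
\eeq
Indeed, this expression is the spatial divergence of the electric field, which vanishes at $t_0$.

{\bf Step 1.} We first show that $\A$ almost solves the Yang--Mills equation itself. Let $G=d_\A^*w$, so that $E=d_\A^*F_\A+d_\A G$. Then $\Box_\A G=d_\A^*E$. At $t_0$ we have $G=0$ and, by \eqref{gauss}, $D_tG=E(\partial_t)$. Proposition \ref{P.energy} and \eqref{resid} give $\|G\|\le C\e^{J/2-C_0-1}$.

On the other hand, $|\partial^lG|\le C\e^{-1-l}$ for all $l$. By interpolation, $\|G\|_{C^{k+1}}\le C\e^{J/4-C_2}$, where $C_2$ is independent of $J$. Hence, for any given $\mathsf k$, we can choose $J$ so large that
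\beq
\|d_\A^*F_\A\|_{C^k}\le C\e^{\mathsf k}.
\label{small}
\eeq

{\bf Step 2.} Consider the semilinear wave system
\beq
L_\A v=-d_\A^*F_\A-Q_\A(v),\qquad v=\partial_tv=0\ \text{ at }t=t_0 .
\label{veq}
\eeq
It has a smooth local solution, supported in a fixed compact set, which continues as long as $\|v\|_{k+1}$ stays bounded. Let $X(t)=\sup_{[t_0,t]}\|v\|_{k+1}$.

The time derivatives of $v$ at $t_0$ are computed from \eqref{veq}. They are polynomials, without constant term, in the derivatives of $d_\A^*F_\A$. So $X(t_0)\le C\e^{\mathsf k-m}$, for an exponent $m$ depending only on $N$. Sobolev's inequality gives $\|Q_\A(v)\|_k\le C\e^{-m}(X^2+X^3)$. After increasing $m$, Proposition \ref{P.higher} yields
\[
X(t)\le C\e^{-m}\big(\e^{\mathsf k}+X(t)^2+X(t)^3\big).
\]
Take $\mathsf k=2m+4$, and fix $J$ accordingly. For small $\e$, a continuity argument shows that $v$ exists on all of $I$, with $X\le C\e^{m+4}$. In particular $\|v\|_{C^1}\le C\e^4$.

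{\bf Step 3.} Let $\A'=\A+v$ and $G'=d_\A^*v$. By \eqref{expand} and \eqref{veq},
\[
d_{\A'}^*F_{\A'}+d_{\A'}G'=0 .
\]
Hence $\Box_{\A'}G'=0$. At $t_0$ we have $G'=0$, and $D_tG'=0$ by \eqref{gauss}. So $G'\equiv0$, and $\A'$ is a Yang--Mills connection for $g_\xi$. We define
\[
A_\e+\Phi_\e\,d\theta=(\Xi^{-1})^*\A' .
\]
By Proposition \ref{P.geom}(iv), its restriction to $[-T,T]\times\R^N$ is a smooth solution of \eqref{ymh}. We set $\zeta=\xi_0'$ on the relevant part of $\Gamma$.

{\bf Step 4.} It remains to verify (a)--(d). For $r<2\delta$ we have $\A'=\e^{-1}\A^0_\mu(z)\,dy^\mu+O(1)$, since $|z||A^0|$ is bounded. There $\Xi$ shifts $y$ by $\e\zeta+O(\e^2)$, and $\Xi$ is within $O(\e)$ of the identity in $C^1$. This gives (a). Conclusion (b) follows from \eqref{curv} and the definition of $B$.

For $|z|\ge1$ we have $\e|\A'(\partial_\theta)|\ge H(1)-C\e$. For $|z|\le1$ we have $\e\A'(\partial_\theta)=\Phi^0(z)+O(\e)$ in $C^1$ with respect to $(s,z)$. Since $\Phi^0$ is a diffeomorphism onto its image, the zero set is a transversal graph $z=O(\e)$ in $C^1$. Applying $\Xi$ gives (c).

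Finally, by \eqref{curv}, the curvature of $A_\e+\Phi_\e\,d\theta$ for $r<\delta$ is
\[
\tfrac12\e^{-2}F^0_{\mu\lambda}(y/\e-\zeta)\,dy^\mu\wedge dy^\lambda+O(\rho^{-1}).
\]
The metric there is $\gamma+|dy|^2+O(\rho)$. By \eqref{gram},
\[
\e\,\cT_{\alpha\beta}(A_\e,\Phi_\e)=-\e^{-3}|D^0\Phi^0|^2(y/\e-\zeta)\,\gamma_{\alpha\beta}(s)+O(\e\rho^{-3}).
\]
Replacing $\phi$ and the volume element by their values at $y=0$ produces another error $O(\e\rho^{-3})\|\phi\|_{W^{1,\infty}}$. The integral of $\e\rho^{-3}$ over $\{r<\delta\}$ is $O(\e|\ln\e|)$, and that of $\e^{-3}|D^0\Phi^0|^2$ is $4\pi+O(\e)$. The region $r\ge\delta$ contributes $O(\e)$, by (b). This proves (d). \qed

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{P.geom}]
Fix $T<T_1<T_2<T_*$. All the tubes below are taken over a compact part of $\Gamma$ containing $\Gamma\cap\{|x^0|\le T_2\}$ in its interior.

{\bf Step 1.} Let $\partial_t$ be the vector field on $\Gamma$ that is orthogonal to the time slices and satisfies $\partial_tx^0=1$. It is timelike, and its flow identifies $\Gamma$ with $(-T_*,T_*)\times\Gamma_0$.

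Regard $\Theta$ as a function on $\R^{1+N}$ independent of $x^0$. At each point of $\Gamma_0$, its differential maps the Minkowski normal space of $\Gamma$ isomorphically onto $\R^3$. By polar decomposition, there is a smooth orthonormal normal frame $\nu_i$ along $\Gamma_0$ in which the matrix of this map is positive definite. Extend the frame by parallel transport along $\partial_t$ in the normal bundle.

In the coordinates $(s,y)$, the Minkowski metric has the form stated in (ii). Here $\omega$ is the normal connection, so $\omega(\partial_t)=0$, and $h=|ds+y^i(d\nu_i)^\top|^2$. At $y=0$ we have $\partial_{y^i}\ln|h|=2\operatorname{div}_\Gamma\nu_i$, which vanishes by minimality.

{\bf Step 2.} Let $x^0(s)$ denote the time of the foot point $s$, so that $x^0(s)-x^0=O(r)$. On $\Gamma$, the covector $d(x^0(s))$ is the tangential projection of $dx^0$. Near $\Gamma$, therefore, both covectors are timelike and lie in the same cone. Choose a logarithmic cutoff $\psi(r)$, equal to $1$ near $0$, for which both the support and $\sup|r\psi'|$ are small. Then
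\[
t=x^0+\psi(r)\,(x^0(s)-x^0)
\]
has timelike differential. It equals $x^0(s)$ near $\Gamma$ and $x^0$ away from $\Gamma$, and $\{|x^0|\le T\}\subset\{|t|<T_1\}$.

Extend $\partial_t$ to a thin tube by keeping $y$ fixed. Using a partition of unity, patch it with $\partial_{x^0}/\partial_{x^0}t$. We obtain a future timelike vector field whose derivative of $t$ is $1$. The slice $\{t=0\}$ is a graph over $\R^N$, and the flow of this field identifies $\{|t|\le T_2\}$ with $M=[-T_2,T_2]\times\R^N$. The Minkowski metric on $M$ then satisfies (i) and (iv), and has the form (ii) in a thin tube.

On $\{t=0\}$ we have $\Theta\cdot y>0$ for small $y\ne0$. We define $u$ by normalizing a convex combination of $y$ and $\Theta$ that equals $y$ near $\Gamma_0$ and equals $\Theta$ outside the set where this inequality holds.

{\bf Step 3.} Let $g_0$ be a Riemannian metric on $\R^N$ that is Euclidean for large $|x|$, and that in the tube is the sum of a metric on $\Gamma_0$ and $|dy|^2$. Let $\varsigma(t)\in[0,1]$ equal $1$ for $t\ge-T_1$ and $0$ near $t_0=-T_2$. Consider
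\[
\varsigma\,\mathsf m+(1-\varsigma)(-dt^2+g_0).
\]
This tensor is positive on the slices and negative on $\partial_t$, so it is a Lorentzian metric satisfying (i). It also satisfies (iii) and (iv). The identity
\[
\varsigma|dy+\omega\times y|^2+(1-\varsigma)|dy|^2=|dy+\varsigma\omega\times y|^2+\varsigma(1-\varsigma)|\omega\times y|^2
\]
shows that it has the form in (ii), with $\varsigma\omega$ in place of $\omega$ and a new $h$.

It remains to restore minimality. Let $\ell(s)=-(n+1)^{-1}\nabla_y\ln|h|(s,0)$, and multiply $h$ by $\exp(\psi_1(y)\,\ell\cdot y)$, where $\psi_1$ is a cutoff supported in the tube and equal to $1$ near $y=0$. Then $\nabla_y\det h=0$ on $\Gamma$. Multiplying $h$ by a positive function preserves (i). Since $\ell=0$ wherever $\varsigma$ is $0$ or $1$, properties (iii) and (iv) are preserved as well. We finish by taking $\delta$ small.
\end{proof}

\end{document}
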